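\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\FN}{F_N}
\newcommand{\FF}{\mathcal{FF}_N}
\newcommand{\CV}{\mathrm{CV}_N}
\newcommand{\Sp}{\mathcal S}
\newcommand{\So}{\mathcal S^{\mathrm{odd}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Higher connectivity for the boundary of the free factor graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a surface of genus $g$ with $p$ punctures, Gabai proved that the space of ending laminations, i.e.\ the Gromov boundary of the curve graph, is $(3g+p-5)$-connected and locally $(3g+p-5)$-connected.

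We establish a counterpart for free groups, with arational trees in the role of ending laminations: for every $N\geq 3$ the Gromov boundary of the free factor graph of $\FN$ is $(N-3)$-connected and locally $(N-3)$-connected.
\end{abstract}

\maketitle

\section{Introduction}

A fully irreducible automorphism $\varphi\in\Out(\FN)$ has an attracting $\R$-tree in the boundary of Outer space, and the branching of this tree is described by the index list of $\varphi$. Coulbois and Lustig \cite{CL} showed that every list with sum at most $N-\frac32$ occurs, in parallel with the theorem of Masur and Smillie \cite{MS} on pseudo-Anosov homeomorphisms. Such realization theorems produce trees one at a time. The subject of this paper is the way in which the trees fit together.

Their natural home is the Gromov boundary $\partial\FF$ of the free factor graph. By \cite{BR,Ham} this is the space of arational trees, where trees with the same dual lamination are identified. The corresponding space for a surface is the space of ending laminations, and Gabai \cite{Ga} proved that it is highly connected, both globally and locally.

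The topology of $\partial\FF$ is much less understood; see the questions in \cite[\S5.6]{Be}. Bestvina, Horbez and Wade \cite{BHW} used an index to decompose it into finitely many zero-dimensional strata, so that it has finite dimension. Bestvina, Chaika and Hensel \cite{BCH} proved that it is path connected and locally path connected for $N\geq 18$. To our knowledge, simple connectivity had not been established in any rank. We prove:

\begin{thm}\label{thm:main}
Let $N\geq 3$, and equip $\partial\FF$ with a visual metric. There is a constant $C$ such that, for $0\leq k\leq N-3$, every continuous map $\phi:S^k\to\partial\FF$ extends to a continuous map $B^{k+1}\to\partial\FF$ whose image has diameter at most $C\diam\phi(S^k)$.

In particular, $\partial\FF$ is $(N-3)$-connected and locally $(N-3)$-connected.
\end{thm}

For curve graphs and $k=0$, a linear bound of this kind is due to Wright \cite{Wr}. The extension theorem of Kuratowski and Dugundji \cite{Du} now gives:

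\begin{cor}
Let $Z$ be a metrizable space of dimension at most $N-2$. Every continuous map from a closed subset of $Z$ to $\partial\FF$ extends continuously to $Z$.
\end{cor}

Gabai works by general position in the sphere of projective measured laminations. For free groups there is no such ambient manifold, and we use instead a coarse form of general position in the spine $K$ of Outer space. Say that a subset $W$ has \emph{codimension at least $c$} if, for every $r$, the $(c-1)$-skeleton of $K$ can be moved off the $r$-neighborhood of $W$ by a continuous map of bounded displacement. The heart of the paper is the following statement.

\begin{thm}\label{thm:codim}
Let $N\geq3$. Every subset of $K$ with bounded projection to $\FF$ has codimension at least $N-1$.
\end{thm}

The proof of Theorem~\ref{thm:main} splits into four steps:
\begin{enumerate}
\item Show that certain complexes of spheres, all of which meet a given loop or arc an odd number of times, are highly connected (section~\ref{sec:odd}).
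\item Deduce, by induction on the rank, that the stabilizer of a proper free factor has codimension at least $N-1$ (sections~\ref{sec:codim} and \ref{sec:stab}).
\item Pass from these stabilizers to arbitrary sets with bounded projection (section~\ref{sec:baire}).
\item Use this to push discs radially towards $\partial\FF$ (section~\ref{sec:proof}).
\end{enumerate}
Step (1) adapts the methods of Hatcher and Vogtmann \cite{Hat,HV04}; Lemma~\ref{lem:odd} is a relative of their degree theorem \cite{HV98}. Step (3) uses the canonical free factors of a non-arational tree as Horbez does in \cite{Hor}, with Baire category in place of stationary measures. It also uses a lemma modeled on the union theorem of Bell and Dranishnikov \cite{BD}. The limiting procedure in step (4) goes back to Bestvina and Mess \cite{BM}.

\section{Preliminaries}

Maps between topological spaces are continuous, except for the coarse projection $\pi$ below and unless otherwise stated. We write $N_r(W)$ for the $r$-neighborhood of $W$.

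\subsection{Sphere systems}
Let $M=M_{n,b}$ be the connected sum of $n$ copies of $S^1\times S^2$ with $b$ open balls removed. We call $n$ the \emph{rank}, the boundary spheres the \emph{legs}, and $3n+b$ the \emph{complexity}. A \emph{system} is an isotopy class of finite collections of disjoint, pairwise non-isotopic spheres, none of which bounds a ball or is parallel to a leg. The non-empty systems are the simplices of the sphere complex $\Sp(M)$.

The \emph{pieces} of a system $\sigma$ are the components of $M$ cut along $\sigma$. If $\sigma\neq\emptyset$, they have smaller complexity than $M$ (the manifold $M_{1,0}$ will not occur). Let $\nu$ be the number of pieces and $\beta$ the first Betti number of the dual graph. Then
\[
|\sigma|=\beta+\nu-1,
\]
and the ranks of the pieces add up to $n-\beta$. The system is \emph{non-separating} if $\nu=1$, and \emph{simple} if $\beta=n$.

The \emph{spine} $K(M)$ is the realization of the poset of simple systems, and $K_\sigma\subset K(M)$ is spanned by those which contain $\sigma$. Let $\Gamma(M)$ be the group of mapping classes which preserve the orientation and each leg, modulo twists about spheres. We use the following standard facts \cite{Hat,HV04}.
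\begin{enumerate}
\item[(S1)] $\Sp(M)$ is contractible if $n\geq1$. The spine is contractible, and the virtually torsion-free group $\Gamma(M)$ acts on it properly and cocompactly.
\item[(S2)] If $M_v$ are the pieces of $\sigma$, then $K_\sigma=\prod K(M_v)$, and $\prod\Gamma(M_v)$ has finite index in the stabilizer of $\sigma$.
\item[(S3)] $\Gamma(M_{n,0})=\Out(F_n)$. If $b\geq1$ or $n\geq2$, filling a leg with a ball gives an exact sequence
\[
1\to F_n\to\Gamma(M_{n,b+1})\to\Gamma(M_{n,b})\to1,
\]
whose kernel acts by pushing that leg along loops.
\end{enumerate}

\subsection{Outer space and the free factor graph}
For $N\geq3$ put $G=\Out(\FN)$, and view $K=K(M_{N,0})$ as the spine of Outer space $\CV$. Let $d_{\rm CV}$ be the Lipschitz metric and $\pi:\CV\to\FF$ the usual coarsely Lipschitz projection. A tree in $\partial\CV$ is \emph{arational} if every proper free factor acts on it freely, and discretely on its minimal subtree. We quote four results.
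\begin{enumerate}
\item[(O1)] $\FF$ is hyperbolic, and geodesics of $\CV$ project to unparametrized quasi-geodesics with uniform constants. Any two points of $\CV$ are joined by a folding path, which is a geodesic, after moving the first point in the closure of its simplex \cite{BF14}.
\item[(O2)] Let $\gamma$ be a folding path, and suppose $d_{\rm CV}(H,H')\leq D\leq d_{\rm CV}(H,\gamma(t))$ for all $t$. Then the nearest point projections of $\pi(H)$ and $\pi(H')$ to the image of $\pi\circ\gamma$ are at distance bounded in terms of $N$ alone (\cite[Proposition~7.2]{BF14} together with \cite[Lemma~4.2]{DT}).
\item[(O3)] A sequence in $\CV$ which converges to an arational tree has unbounded projection to $\FF$ \cite{BR,Ham}.
\item[(O4)] There is a $G$-equivariant Borel map $\mathcal A$ which assigns to every non-arational tree of $\partial\CV$ a non-empty finite set of conjugacy classes of non-trivial proper free factors (\cite{Re,Hor}; see also \cite[\S5]{BGH}).
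\end{enumerate}

We also need to know that the usual contraction of Outer space is controlled in $\FF$.

\begin{lem}\label{lem:contract}
There is $C=C(N)$ with the following property. Let $g:S^j\to K$ be a map and $z_0\in S^j$. Then $g$ extends to a map $B^{j+1}\to K$ whose projection lies in the $C$-neighborhood of the union of the geodesics $[\pi g(z_0),\pi g(z)]$.
\end{lem}

\begin{proof}
Choose a basis $a_1,\dots,a_N$ whose rose is a collapse of $g(z_0)$. For $T\in\CV$, let $p(T)$ be the midpoint of the projection of the axis of $a_2$ to the axis of $a_1$. Let $R(T)$ be the rose with petals of lengths $d(p(T),a_ip(T))$. Its universal cover has an obvious morphism to $T$.

Skora's construction factors this morphism through trees $T_t$, $0\leq t\leq1$, which depend continuously on $(T,t)$; see \cite[\S\S3--4]{GL}. For $s<t$ there is a morphism $T_s\to T_t$, and $a_1$ has the same length in both trees. After normalizing, the distance from $T_s$ to $T_t$ is therefore the logarithm of the ratio of their covolumes. Thus $t\mapsto T_t$ is a reparametrized geodesic.

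This homotopy moves $g$ into the open simplex of the rose, where it can be contracted. Now apply (O1), and the retraction $\CV\to K$, which keeps each point in the closure of its simplex.
\end{proof}

\section{Complexes of odd spheres}\label{sec:odd}

For a complex $X$, let $\kappa(X)$ be the supremum of the integers $c$ such that $X$ is $(c-2)$-connected. Thus $\kappa(\emptyset)=0$ and $\kappa(X*X')\geq\kappa(X)+\kappa(X')$. We use repeatedly the following observation:
\begin{enumerate}
\item[$(*)$] Suppose that $X'$ is obtained from $X$ by attaching joins $\Sigma*L$ along $\partial\Sigma*L$, where each $\Sigma$ is a simplex with $|\Sigma|-1+\kappa(L)\geq c$. If $\kappa(X')\geq c$, then $\kappa(X)\geq c$.
\end{enumerate}
Indeed, we attach contractible complexes along $(c-2)$-connected ones, so the pair $(X',X)$ is $(c-1)$-connected.

Fix $z\in H^2(M;\Z/2)$. A sphere or a leg is \emph{odd} or \emph{even} according to the value of $z$ on it. The number of odd legs is even. Let $\So(M)\subset\Sp(M)$ be the full subcomplex spanned by the odd spheres. Pieces carry the restriction of $z$.

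\begin{lem}\label{lem:odd}
\begin{enumerate}
\item If $M$ is closed and $z\neq0$, then $\So(M)$ is contractible.
\item If $M$ has rank $n$, at least one odd leg, and exactly $e$ even legs, then $\kappa(\So(M))\geq 2n+e-1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The spheres of a simple system generate $H_2(M;\Z/2)$, so one of them is odd. Taking the odd part thus defines a poset map from simple systems to simplices of $\So(M)$. The preimage of the set of simplices containing $\sigma$ is $K_\sigma$, which is contractible. By Quillen's fiber lemma, $\So(M)\simeq K(M)$.

(2) We induct on the complexity. We may assume that $2n+e\geq2$. Let $x$ be an odd leg.

Suppose first that there is an even leg $y$. Filling it gives a manifold $M^-$ to which $z$ extends. Call a vertex of $\So(M)$ \emph{special} if it cuts off a three-holed sphere containing $y$ and one other leg. Special vertices exist (use $x$), and no two of them are adjacent.

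Let $X$ be spanned by the other vertices. Filling $y$ defines a simplicial map $X\to\So(M^-)$. A system lying over $\tau$ is obtained by placing $y$ either in a piece of $\tau$ or between two parallel copies of a sphere of $\tau$. Hence the preimage of an interior point of $\tau$ is the tree dual to the lift of $\tau$ to the universal cover of $M^-$. So the map is a homotopy equivalence.

The link of each special vertex lies in $X$ and is mapped isomorphically onto $\So(M^-)$. Consequently $\So(M)$ is homotopy equivalent to the join of $\So(M^-)$ with a non-empty set. This gives $\kappa(\So(M))\geq\kappa(\So(M^-))+1$, as required.

Suppose now that $e=0$, so that $n\geq1$. For a system $\tau$, let $M_\tau$ be the piece containing $x$ of the even part of $\tau$. The systems $\tau$ for which $M_\tau$ has complexity at least $i$ form a subcomplex. As $i$ decreases, these subcomplexes grow from $\So(M)$ to the contractible complex $\Sp(M)$.

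Each step attaches joins $\Sigma*L$ as in $(*)$. Here $\Sigma$ is a non-empty system of even spheres, all adjacent to $M_\Sigma$, and
\[
L=\So(M_\Sigma)*\Sp(M_1)*\dots*\Sp(M_l),
\]
where $M_1,\dots,M_l$ are the other pieces of $\Sigma$. If some $M_i$ has positive rank, then $L$ is contractible. Otherwise $M_\Sigma$ has rank $n-|\Sigma|+l$. It has $|\Sigma|+m$ even legs, where $m$ counts the spheres of $\Sigma$ with both sides on $M_\Sigma$. By induction,
\[
|\Sigma|-1+\kappa(L)\ \geq\ 2n-2+2l+m\ \geq\ 2n-1,
\]
since $l$ and $m$ cannot both vanish. Now apply $(*)$.
\end{proof}

Let $Y(M)\subset\So(M)$ be the subcomplex of non-separating systems.

\begin{lem}\label{lem:nonsep}
In both cases of Lemma~\ref{lem:odd} one has $\kappa(Y(M))\geq n$, where $n$ is the rank of $M$.
\end{lem}

\begin{proof}
We induct on the complexity, and may assume $n\geq1$. Then $\kappa(\So(M))\geq n$. Filter $\So(M)$ by the number of edges of the dual graph which are not loops. The first term of this filtration is $Y(M)$.

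Each step attaches joins $\Sigma*L$, where the dual graph of $\Sigma$ has no loops and $L$ is the join of the complexes $Y(M_v)$ of its pieces. Every piece has an odd leg, so $\kappa(L)\geq n-\beta$. As $\Sigma$ has at least two pieces, $\beta\leq|\Sigma|-1$. Hence $(*)$ applies with $c=n$.
\end{proof}

The next two complexes are the ones which will be used. In both, every system has a piece of positive rank.

\begin{prop}\label{prop:complexes}
\begin{enumerate}
\item Let $M=M_{n,2}$ with $n\geq2$ and both legs odd. The complex $Y_1\subset\So(M)$ of non-simple systems satisfies $\kappa(Y_1)\geq n$.
\item Let $M=M_{N,0}$ with $N\geq2$ and $z\neq0$, and let $0\neq\lambda\in H^1(M;\Z/2)$. The complex $Y_2\subset Y(M)$ of systems on whose complement $\lambda$ is non-zero satisfies $\kappa(Y_2)\geq N-1$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The $(n-1)$-skeleton of $\So(M)$ is $(n-2)$-connected by Lemma~\ref{lem:odd}. Its only simplices outside $Y_1$ are the non-separating systems $\sigma$ of $n$ spheres. It suffices to show that $\partial\sigma$ is null-homotopic in $Y_1$.

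In the complement of $\sigma$, take the sphere $s$ which encloses one leg of $M$ and the two sides of one sphere of $\sigma$. It is odd, it separates $M$, and it is a vertex of $\Sp(M)$ since $n\geq2$. Hence the cone $s*\partial\sigma$ lies in $Y_1$.

(2) The classes dual to the spheres of a non-separating system $\sigma$ are linearly independent. They span the kernel of restriction to the complement. So if $\sigma\notin Y_2$, there is a unique face $\Sigma\subset\sigma$ whose classes add up to $\lambda$.

Thus $Y(M)$ is obtained from $Y_2$ by attaching the joins $\Sigma*Y(M')$, where $M'$ is the piece of $\Sigma$. By Lemma~\ref{lem:nonsep} we have $|\Sigma|-1+\kappa(Y(M'))\geq N-1$, and $(*)$ applies.
\end{proof}

\section{Coarse codimension}\label{sec:codim}

In this section every group $\Gamma$ is virtually torsion-free and acts properly and cocompactly on a contractible polyhedral complex $X$, equipped with a path metric. Subsets of $\Gamma$ are identified with subsets of $X$ through an orbit map $g\mapsto gx_0$.

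The complex $X$ is uniformly contractible: each $D$-ball contracts in the concentric $D'$-ball, with $D'$ depending only on $D$. A map from a subcomplex of $X$ to $X$ is \emph{bounded} if its displacement is bounded. By uniform contractibility, a bounded map extends to a bounded map of $X$, and is homotopic to the inclusion by a homotopy with bounded tracks.

\begin{defn}
For $W\subset X$ we write $\codim W\geq c$ if, for every $r$, there is a bounded map $X^{(c-1)}\to X\setminus N_r(W)$. For $c\leq0$ the condition is empty.
\end{defn}

These maps may be taken cellular. A quasi-isometry between two such complexes lies at bounded distance from a cellular map, so codimension is invariant under quasi-isometries of pairs. In particular, the codimension of a subgroup $P\leq\Gamma$ does not depend on $X$, and does not change when $P$ and $\Gamma$ are replaced by subgroups of finite index.

\begin{lem}\label{lem:fill}
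Let $f:X^{(c-1)}\to X\setminus N_r(W)$ have displacement at most $\Delta$. There are a number $R\geq r$ and a function $D\mapsto D'$, depending only on $X$, $r$ and $\Delta$, such that for $0\leq j\leq c-1$ every map
\[
S^{j-1}\to B(x,D)\setminus N_R(W)
\]
extends to a map $B^j\to B(x,D')\setminus N_r(W)$. For $j=0$ this means that the latter set is non-empty.
\end{lem}

\begin{proof}
Fill the sphere in a ball of controlled radius, make the filling cellular, and apply $f$. The boundary of the resulting disc is joined to the given sphere by a homotopy whose tracks have diameter less than some $\Delta'=\Delta'(X,\Delta)$. Take $R=r+\Delta'$.
\end{proof}

Conversely, such fillings produce bounded maps by \emph{induction on skeleta}. Given $r$, one puts $r_{c-1}=r$ and lets $r_{j-1}$ be the number $R$ which belongs to $r_j$. One then maps the $j$-skeleton to the complement of $N_{r_j}(W)$, for $j=0,\dots,c-1$ in turn.

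\begin{lem}\label{lem:union}
\begin{enumerate}
\item The sets of codimension at least $c$ are closed under taking subsets, bounded neighborhoods and finite unions.
\item Let $P\leq\Gamma$ satisfy $\codim P\geq c$, and let $V\subset\Gamma$. If $\codim(V\cap Vs^{-1})\geq c$ for every $s\in\Gamma\setminus P$, then $\codim V\geq c$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Only unions need an argument. Let $f_2$ avoid $N_r(W_2)$, with displacement at most $\Delta$. Let $f_1$ be cellular and avoid $N_{r+\Delta}(W_1)$. Then $f_2\circ f_1$ avoids $N_r(W_1\cup W_2)$.

(2) Lemma~\ref{lem:fill} applies with the same constants to all subsets of all cosets $gP$. Fix $r$. For such subsets, the induction on skeleta uses radii $r_0\geq\dots\geq r_{c-1}=r$, and each cell is mapped into a ball of some radius $\Delta$ about one of its points. These numbers depend only on $r$ and $P$.

Let $V'$ be the union of the sets $V\cap Vs^{-1}$ over the finitely many $s\notin P$ with $d(x_0,sx_0)\leq2(\Delta+r_0)$. By (1), $\codim V'\geq c$. The points of $V\setminus V'$ in any ball of radius $\Delta+r_0$ lie in a single coset of $P$. Hence the induction on skeleta can be carried out for $V\setminus V'$, and gives a bounded map avoiding $N_r(V\setminus V')$. As in (1), precompose it with a map which avoids a large enough neighborhood of $V'$.
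\end{proof}

\begin{lem}\label{lem:ext}
\begin{enumerate}
\item If $P_i\leq\Gamma_i$ has codimension at least $c_i\geq0$, then $P_1\times P_2\leq\Gamma_1\times\Gamma_2$ has codimension at least $c_1+c_2$.
\item Let $1\to\Lambda\to\Gamma\to\bar\Gamma\to1$ be exact, with $\Lambda$ free of finite rank. Suppose that the image $\bar P$ of $P\leq\Gamma$ has codimension at least $c\geq0$. Then $\codim P\geq c$. If moreover $P\cap\Lambda$ has infinite index in $\Lambda$, then $\codim P\geq c+1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Extend the maps for $P_1$ and $P_2$ boundedly to the whole complexes, and take their product. A cell $e_1\times e_2$ of dimension less than $c_1+c_2$ has $\dim e_i<c_i$ for some $i$.

(2) We may assume that $\Gamma$ is torsion-free, and choose an equivariant cellular map $p:X\to\bar X$. The preimage of a ball lies in a uniform neighborhood of a translate of $\Lambda x_0$. Such a neighborhood can be mapped to the Cayley tree of $\Lambda$ and back, so that the composite is boundedly homotopic to the inclusion. Therefore:
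\begin{enumerate}
\item[$(\dagger)$] For each $D$ there is $D'$ such that every sphere in $p^{-1}(B(\bar x,D))$ bounds a disc in $p^{-1}(B(\bar x,D'))$. The diameter of the disc is bounded in terms of $D$ and the diameter of the sphere.
\end{enumerate}

Let $\bar f:\bar X^{(c-1)}\to\bar X\setminus N_R(\bar P)$ be bounded. Subdivide $X^{(c-1)}$ so that $\bar fp$ maps each cell to a set of diameter at most $1$. By $(\dagger)$ we construct, cell by cell, a bounded map $f:X^{(c-1)}\to X$ with $d(pf,\bar fp)\leq C$, where $C$ does not depend on $R$. Since $R$ is arbitrary, $\codim P\geq c$.

Now let $P\cap\Lambda$ have infinite index. Fix $r$, and take $R$ much larger than $r$. Extend $f$ over each $c$-cell by a disc $h$, lying in a ball $B(gx_0,D)$ with $D$ uniform.

There is a finite set $S\subset\Lambda$ such that for every $g\in\Gamma$ some $u\in S$ satisfies $d(gu,P)>r+D$. Indeed, only finitely many cosets $Pg$ meet $N_{r+D}(P)$. For each of them, the elements of $g\Lambda\cap N_{r+D}(P)$ form finitely many orbits under $P\cap\Lambda$, and so they do not exhaust $g\Lambda$.

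The translate of $h$ by $gug^{-1}\in\Lambda$ avoids $N_r(P)$, and has the same $p$-image as $h$. By $(\dagger)$, the boundaries of the two discs are joined by a homotopy of uniformly bounded diameter. The $p$-image of this homotopy stays near that of the boundary of $h$, at a distance which does not depend on $R$. So the homotopy avoids $N_r(P)$ too. Replacing $h$ by the union of this homotopy and the translated disc, we obtain the required map on $X^{(c)}$.
\end{proof}

\begin{lem}\label{lem:action}
Let $\Gamma$ have finite index in $\Gamma(M)$, let $P\leq\Gamma$, and let $Y\subset\Sp(M)$ be a $\Gamma$-invariant subcomplex with $\kappa(Y)\geq c$. Suppose that for each simplex $\sigma$ of $Y$ the group $P_\sigma=P\cap\Gamma_\sigma$ has codimension at least $c-\dim\sigma$ in the stabilizer $\Gamma_\sigma$. Then $\codim P\geq c$.

Moreover, there is $C_0$, independent of $r$, such that the maps $f$ avoiding $N_r(P)$ can be chosen as follows: each point $x$ lies within $C_0$ of some $K_\sigma$, $\sigma\in Y$, which contains $f(x)$.
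\end{lem}

\begin{proof}
We may assume that $\Gamma$ acts freely on $K(M)$. Since $Y$ is $(c-2)$-connected, there is an equivariant simplicial map $y$ from a subdivision $Z$ of $K(M)^{(c-1)}$ to $Y$. By cocompactness, each simplex $\rho$ of $Z$ is contained in $N_{C_0}(K_{y(\rho)})$ for some fixed $C_0$.

We claim that the fillings of Lemma~\ref{lem:fill} exist, for $W=P$, inside each $K_\sigma$, for $j\leq c-1-\dim\sigma$, and with constants independent of $\sigma$. Fix $r$. If $K_\sigma$ misses $N_r(P)$, uniform contractibility of $K_\sigma$ suffices; note that there are finitely many $\Gamma$-orbits of $\sigma$.

A bounded set meets only finitely many of the $K_\sigma$. Hence the remaining $\sigma$ form finitely many $P$-orbits, and for each of them $P_\sigma$ acts cocompactly on $K_\sigma\cap N_r(P)$. So this intersection lies in a neighborhood of a $P_\sigma$-orbit in $K_\sigma$. Conversely, any neighborhood of that orbit lies in a neighborhood of $P$. Lemma~\ref{lem:fill}, applied to $P_\sigma\leq\Gamma_\sigma$, proves the claim.

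Now construct $f$ by induction on the skeleta of the barycentric subdivision of $Z$, mapping the simplex $\rho_0<\dots<\rho_j$ into $K_{y(\rho_0)}$. Its faces have already been mapped there, because $K_{y(\rho_1)}\subset K_{y(\rho_0)}$. The claim provides the extension, because
\[
j\leq c-1-\dim\rho_0\leq c-1-\dim y(\rho_0).\qedhere
\]
\end{proof}

\section{Stabilizers of arcs and of free factors}\label{sec:stab}

For an arc $\gamma$ in $M$ with endpoints on the legs, let $P_\gamma\leq\Gamma(M)$ be the stabilizer of its homotopy class. If $\gamma$ joins a leg $x$ to a different leg $x'$, the kernel in (S3) for the leg $x'$ acts freely on the classes of such arcs. So it meets $P_\gamma$ trivially.

\begin{prop}\label{prop:arc}
If $\gamma$ joins two different legs of $M_{n,b}$, then $\codim P_\gamma\geq n$.
\end{prop}

\begin{proof}
We induct on $n$. For $n=0$ there is nothing to prove. By Lemma~\ref{lem:ext}(2) we may fill all legs except the two endpoints $x,x'$. Filling $x'$ as well settles the case $n=1$, by the same lemma.

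Let $n\geq2$, and let $z$ be intersection with $\gamma$ modulo $2$. We apply Lemma~\ref{lem:action} to the stabilizer of $z$ and the complex $Y_1$ of Proposition~\ref{prop:complexes}.

Let $\sigma\in Y_1$, and put $\gamma$ in minimal position with $\sigma$. Then $\gamma$ is cut into subarcs whose homotopy classes in the pieces are well defined. A finite index subgroup $Q$ of the stabilizer of $\sigma$ in $P_\gamma$ preserves each of these classes. Every piece has an odd leg, hence contains a subarc joining two different legs.

All pieces have rank less than $n$. This is clear if $\beta\geq1$. If $\beta=0$, the dual graph is a tree. A piece corresponding to a leaf cannot contain both $x$ and $x'$, as its sphere is odd, so it has positive rank. There are at least two such pieces.

By induction and Lemma~\ref{lem:ext}(1) we get $\codim Q\geq n-\beta$. If $\nu\geq2$, then $\dim\sigma\geq\beta$, which is enough.

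If $\nu=1$, then $\dim\sigma=\beta-1$, and the only piece has rank $n-\beta\geq1$. The first subarc joins $x$ to a side of $\sigma$, and the last one joins a side of $\sigma$ to $x'$. Fill the leg $x'$. The kernel meets $Q$ trivially because of the last subarc, while the image of $Q$ still preserves the first one. By induction and Lemma~\ref{lem:ext}(2) we get $\codim Q\geq n-\beta+1=n-\dim\sigma$.
\end{proof}

\begin{prop}\label{prop:factor}
Let $N\geq2$, and let $A$ be a non-trivial proper free factor of $\FN$. The stabilizer $P_A\leq\Out(\FN)$ of its conjugacy class has codimension at least $N-1$.

For $N\geq3$, the maps $f:K^{(N-2)}\to K\setminus N_r(P_A)$ can be chosen so that $d(\pi(x),\pi f(x))$ is bounded independently of $x$ and $r$.
\end{prop}

\begin{proof}
We induct on $N$. Let $w$ be a basis element of $A$, and let $z$ be intersection with $w$ modulo $2$ in $M=M_{N,0}$. Let $\lambda\neq0$ be a class in $H^1(M;\Z/2)$ which vanishes on $A$. We apply Lemma~\ref{lem:action} to the stabilizer $\Gamma$ of $z$ and $\lambda$, the subgroup $P_A\cap\Gamma$, and the complex $Y_2$ of Proposition~\ref{prop:complexes}. The second assertion will then follow, since the subcomplexes $K_\sigma$ have uniformly bounded projections to $\FF$.

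Let $\sigma\in Y_2$, with piece $M'$ of rank $n=N-|\sigma|\geq1$, and put $B=\pi_1M'$. We must show that the stabilizer of $\sigma$ in $P_A$ has codimension at least $N-1-\dim\sigma=n$.

Let $T$ be the Bass--Serre tree of $\sigma$, and $v$ the vertex fixed by $B$. The edges at $v$ are the lifts of the legs of $M'$ to its universal cover. As $w$ crosses $\sigma$, the group $A$ has a non-degenerate minimal subtree $T_A$. Each translate $gT_A$ containing $v$ defines a pair
\[
A'=B\cap gAg^{-1},\qquad E'=\{\text{edges of $gT_A$ at $v$}\}.
\]
Since $T_A/A$ is finite, $E'/A'$ is finite and there are finitely many $B$-orbits of such pairs. So a finite index subgroup $Q\leq\Gamma(M')$ of the stabilizer of $\sigma$ in $P_A$ preserves each orbit. Each $A'$ is a free factor of $B$, and $A'\neq B$ because $\lambda$ does not vanish on $B$.

\emph{Case 1: some $A'$ is non-trivial.} Then $n\geq2$. Pick $\tilde y\in E'$, a lift of a leg $y$, and let $\Lambda\cong B$ be the kernel in (S3) for this leg. An element of $\Lambda$ has a lift which commutes with $B$ and acts on the lifts of $y$ by $a\tilde y\mapsto au\tilde y$, for the corresponding $u\in B$.

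If this element lies in $Q$, the lift sends $(A',E')$ to a translate by an element of $B$ which normalizes $A'$. That element lies in $A'$, since free factors are malnormal. Hence $E'$ is preserved, and $u\tilde y\in E'$. This confines $u$ to finitely many cosets of $A'$, so $Q\cap\Lambda$ has infinite index in $\Lambda$.

After filling all legs, $Q$ maps into $P_{A'}\leq\Out(B)$, which by induction has codimension at least $n-1$. Repeated use of Lemma~\ref{lem:ext}(2), with $y$ as the first leg to be filled, gives $\codim Q\geq n$.

\emph{Case 2: all $A'$ are trivial.} Then all sets $E'$ are finite. The axis of $w$ enters and leaves some vertex of $T$ through lifts of two different legs. Otherwise $w$ would cross a single sphere of $\sigma$ alternately in opposite directions, hence an even number of times.

So some $E'$ contains lifts of two different legs. They determine an arc of $M'$, whose class is preserved by a finite index subgroup of $Q$. Proposition~\ref{prop:arc} gives $\codim Q\geq n$.
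\end{proof}

\section{Sets with bounded projection}\label{sec:baire}

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
By Lemma~\ref{lem:union}(1) it suffices to treat a subset $W\subset G$ such that $\pi(Wx_0)$ is bounded. Let $\mathcal I$ be the family of subsets of $G$ of codimension at least $N-1$. It is closed under subsets, finite unions and right translations. By Proposition~\ref{prop:factor} it contains all finite sets.

In the Stone--\v Cech compactification $\beta G$, the closures $\overline V$ of the subsets $V\subset G$ form a basis of compact open sets. Put
\[
\Omega=\beta G\setminus\bigcup_{V\in\mathcal I}\overline V.
\]
This set is compact, disjoint from $G$, and invariant under right translations. By compactness, a set $V$ belongs to $\mathcal I$ if and only if $\overline V\cap\Omega=\emptyset$. We assume that $\overline W\cap\Omega\neq\emptyset$, and derive a contradiction.

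The map $\theta(g)=g^{-1}x_0$ extends continuously to $\theta:\beta G\to\overline{\rm CV}_N$, with $\theta(\omega s)=s^{-1}\theta(\omega)$ for $s\in G$. The action on $\CV$ is proper, so $\theta(\Omega)\subset\partial\CV$. The set $\theta(W)$ has bounded projection to $\FF$. By (O3), no tree in $\theta(\overline W\cap\Omega)$ is arational.

By (O4), $\mathcal A\circ\theta$ is therefore a Borel map from the compact space $\overline W\cap\Omega$ to a countable set. Borel sets have the Baire property. Hence there are a value $\mathcal A_0$ and a subset $V\subset W$ such that the open subset $O=\overline V\cap\Omega$ of $\Omega$ is non-empty, and $\mathcal A\circ\theta=\mathcal A_0$ on a comeager subset of $O$.

Let $P\leq G$ be the stabilizer of the finite set $\mathcal A_0$. A finite index subgroup of $P$ fixes the class of a non-trivial proper free factor, so $P\in\mathcal I$ by Proposition~\ref{prop:factor}.

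Let $s\in G$ be such that $O\cap Os^{-1}\neq\emptyset$. This set is open in $\Omega$, and $s$ acts on $\Omega$ by a homeomorphism. So it contains a point $\omega$ with
\[
\mathcal A_0=\mathcal A(\theta(\omega s))=s^{-1}\mathcal A(\theta(\omega))=s^{-1}\mathcal A_0,
\]
and $s\in P$.

Thus for $s\notin P$ the closure of $V\cap Vs^{-1}$ misses $\Omega$, which means that $V\cap Vs^{-1}\in\mathcal I$. Lemma~\ref{lem:union}(2) now gives $V\in\mathcal I$. This contradicts $O\neq\emptyset$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

Fix a vertex $o$ of $\FF$. We write $x\cdot x'$ for the Gromov product at $o$ on $\FF\cup\partial\FF$, and $|x|=d(o,x)$. These notations are applied to points of $K$ through $\pi$. The letter $C$ denotes constants which depend only on $N$ and may change from line to line. For a map $g$ to $K$ or to $\partial\FF$ we put
\[
\lev(g)=\inf_{z,z'}\,g(z)\cdot g(z').
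\]

Theorem~\ref{thm:codim} allows us to leave any ball of $\FF$, but gives no control on the direction in which we leave it. The next lemma supplies this control. It is essential that its constant $C$ does not depend on $L$.

\begin{lem}\label{lem:radial}
For every $L$ there is $D$ with the following property. For every map $h:Z\to K$ from a compact polyhedron of dimension at most $N-2$, there is a map $h':Z\to K$ such that, for all $z\in Z$,
\[
|h'(z)|\geq L,\qquad h(z)\cdot h'(z)\geq|h(z)|-C,\qquad d(\pi h(z),\pi h'(z))\leq D.
\]
\end{lem}

\begin{proof}
By cellular approximation we may assume that $h(Z)\subset K^{(N-2)}$. Theorem~\ref{thm:codim} gives a bounded map $f_2:K^{(N-2)}\to K$ with $|f_2(x)|\geq L$ for all $x$. Let $\Delta$ be a bound for $d_{\rm CV}(x,f_2(x))$. It depends only on $L$.

By (O1) and compactness there are finitely many compact folding paths such that, for each $z$, one of them projects $C$-close to a geodesic $[o,\pi h(z)]$, in the Hausdorff sense. The points $x\in K$ with $d_{\rm CV}(x,\gamma(t))<\Delta$ for one of these paths $\gamma$ and some $t$ form a bounded subset of $K$. By Proposition~\ref{prop:factor} there is a cellular map $f_1:K^{(N-2)}\to K^{(N-2)}$ which avoids this subset and satisfies $d(\pi(x),\pi f_1(x))\leq C$.

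Put $h'=f_2\circ f_1\circ h$. The first and third inequalities are clear. For the second, the point $\pi f_1h(z)$ is $C$-close to $\pi h(z)$, and so is its nearest point projection to $[o,\pi h(z)]$. By (O2), the projection of $\pi h'(z)$ to this geodesic is $C$-close to $\pi h(z)$ as well. By hyperbolicity, this is the second inequality.
\end{proof}

\begin{lem}\label{lem:deep}
For every $L$ there is $L'\geq L$ with the following property. Let $1\leq j\leq N-2$, and let $g:S^{j-1}\to K$ satisfy $|g|\geq L'$. Then $g$ extends to a map $\hat g:B^j\to K$ with
\[
|\hat g|\geq L\qquad\text{and}\qquad\lev(\hat g)\geq\lev(g)-C.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:contract} and hyperbolicity, $g$ has an extension $h$ with $\lev(h)\geq\lev(g)-C_1$, where $C_1=C_1(N)$. If $\lev(g)\geq L+C_1$, then $|h|\geq L$ and we are done. So assume $\lev(g)<L+C_1$.

Let $h'$ and $D$ be given by Lemma~\ref{lem:radial}. Then $|h'|\geq L$, and $h'(z)\cdot h(z)\geq\lev(g)-C$ for all $z$.

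Apply Lemma~\ref{lem:contract} cell by cell to a fine subdivision of $S^{j-1}$ times an interval. This gives a homotopy from $g$ to $h'|_{S^{j-1}}$ whose tracks have projections of diameter at most some $D'=D'(D,N)$. Take $L'=L+C_1+D'$. Every point $x$ on the track of $z$ then satisfies
\[
|x|\ \geq\ x\cdot g(z)\ \geq\ L+C_1\ >\ \lev(g).
\]
Let $\hat g$ be this homotopy on a collar of the boundary, and $h'$ on the rest of the disc.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\phi:S^k\to\partial\FF$ be a non-constant map, with $k\leq N-3$. A visual metric is comparable to $e^{-\varepsilon\,\xi\cdot\eta}$ for some $\varepsilon>0$. So it suffices to find an extension $f$ with $\lev(f)\geq\lev(\phi)-C$.

Let $f_0:B^{k+1}\to K$ be constant, with value very close to a point of $\phi(S^k)$. There is a number $\ell_0\geq\lev(\phi)-C$ with $|f_0|\geq\ell_0$ and $f_0(z)\cdot\phi(z)\geq\ell_0$ on $S^k$. Put $\ell_i=\ell_0+i$. We construct maps $f_i:B^{k+1}\to K$ such that:
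\begin{enumerate}
\item[(a)] $|f_i|\geq\ell_i$;
\item[(b)] $f_i(z)\cdot\phi(z)\geq\ell_i$ for $z\in S^k$;
\item[(c)] $f_i(z)\cdot f_{i+1}(z)\geq\ell_i-C$ for $z\in B^{k+1}$.
\end{enumerate}

Suppose that $f_i$ is given. Put $L_{k+1}=\ell_{i+1}$, and let $L_{j-1}$ be the number which Lemma~\ref{lem:deep} associates to $L_j$. Let $C_2=C_2(N)$ be a sufficiently large constant. Triangulate $B^{k+1}$ so finely that $\pi f_i$ maps each simplex to a set of diameter at most $C$, and that the restriction of $\phi$ to each simplex of $S^k$ has level at least $\ell_{i+1}+C_2$.

We first define $f_{i+1}$ on the vertices, with $|f_{i+1}(v)|\geq L_0$. For $v\in S^k$ we choose a point with $f_{i+1}(v)\cdot\phi(v)\geq\ell_{i+1}+C_2$. For an interior vertex we use Lemma~\ref{lem:radial}, with $Z$ a point, to get $f_{i+1}(v)\cdot f_i(v)\geq\ell_i-C$. By (b), this last inequality holds at the vertices of $S^k$ as well.

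Now extend over the $j$-simplices, for $j=1,\dots,k+1$, by Lemma~\ref{lem:deep}, so that $|f_{i+1}|\geq L_j$ on them. This gives (a). Each of these at most $N-2$ steps lowers the level by at most $C$. Hence the level of $f_{i+1}$ on any simplex is at least its level on the vertices of that simplex, minus $C$. This gives (c). For the simplices of $S^k$ it gives (b), if $C_2$ is large enough.

In a hyperbolic space, for small $\varepsilon>0$, any finite chain of points satisfies
\[
e^{-\varepsilon\,x_0\cdot x_m}\leq C\sum_{t<m}e^{-\varepsilon\,x_t\cdot x_{t+1}}.
\]
So (c) implies $f_i(z)\cdot f_{i'}(z)\geq\ell_i-C$ for all $i'\geq i$. Therefore $\pi f_i(z)$ converges to a point $f(z)\in\partial\FF$, with $f_i(z)\cdot f(z)\geq\ell_i-C$. By (b), $f$ extends $\phi$.

If $z'$ is close enough to $z$, then $f_i(z)\cdot f_i(z')\geq\ell_i-C$, and hence $f(z)\cdot f(z')\geq\ell_i-C$. Since $i$ is arbitrary, $f$ is continuous. Finally, $f_0$ is constant, so the case $i=0$ gives $\lev(f)\geq\lev(\phi)-C$.
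\end{proof}

\section{Discussion}

\subsection{The range of connectivity}
We do not know whether the bound $N-3$ is optimal. Bestvina and Feighn \cite{BF00} proved that $\Out(\FN)$ is $(2N-5)$-connected at infinity, and it is natural to ask whether $\partial\FF$ is $(2N-5)$-connected.

The value $N-1$ enters sections~\ref{sec:baire} and \ref{sec:proof} only through Proposition~\ref{prop:factor}. If that proposition holds with some $c$ in place of $N-1$, the same proofs show that $\partial\FF$ is $(c-2)$-connected and locally so. Our argument stops at $N-1$ because the complex $Y_2$ has dimension $N-2$, and in higher dimensions one meets systems all of whose pieces are simply connected.

\subsection{The index along a disc}
For a surface, a family of ending laminations passes through the strata of \cite{MS} as singularities collide and separate. For free groups, \cite{CL} provides a point of $\partial\FF$ for each non-maximal index list, and Theorem~\ref{thm:main} joins these points by paths and discs. As the strata of \cite{BHW} are zero-dimensional, no non-constant path stays in one of them. Our construction does not tell which index lists occur along a path. In particular, we do not know whether any two attracting trees can be joined through trees of uniformly bounded index, with a bound independent of $N$ away from the endpoints.

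\end{document}
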